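\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Lines}{{\mathcal L}}
\newcommand{\Fam}{{\mathcal F}}
\newcommand{\mm}{{\mathfrak m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
    {\renewcommand\theinnertheorem{#1}\innertheorem}
    {\endinnertheorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Hilbert's fourth problem and hyperbolic groups]
{Hilbert's Fourth Problem on Manifolds with Hyperbolic Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Hilbert's fourth problem on closed manifolds of dimension at least three whose fundamental group is infinite and word hyperbolic. A continuous symmetric metric on such a manifold whose geodesics are locally straight is a constant multiple of the Hilbert metric of a strictly convex projective structure. The asymmetric solutions are combinations of the Funk metric, its reverse, and a closed $1$-form. No differentiability is assumed.
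\end{abstract}
\maketitle

\begin{flushright}
\begin{small}
\parbox{4in}{{\sl In dealing with mathematical problems, specialization plays, as I believe, a still more important part than generalization.}} \\
--- D. Hilbert
\end{small}
\end{flushright}

\section{Introduction}

When Hilbert asked for all geometries in which straight lines are shortest, he had two families of examples at hand: Minkowski's normed spaces and his own metrics on convex bodies. The work of Busemann, Pogorelov, and Szab\'o~\cite{Busemann:1976,Pogorelov,Szabo} has since shown that the local solutions depend on an arbitrary function. Our subject is the global problem: {\sl to find all the solutions that live on a given closed manifold.}

Let $d$ be a continuous, possibly asymmetric, length metric on a connected manifold $M$. We call $d$ {\sl locally projective} if every point has a neighborhood that can be identified with an open convex subset of $\R^n$ in such a way that $d(x,y)+d(y,z)=d(x,z)$ exactly when $y$ lies on the segment $xz$.

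The basic examples come from a bounded, open, strictly convex set $\Omega\subset\R^n\subset\R P^n$. If $\xi$ is the point where the ray from $x$ through $y$ leaves $\Omega$, the {\sl Funk metric} and the {\sl Hilbert metric} are
$$
F(x,y)=\log\frac{|x-\xi|}{|y-\xi|}\quad\text{and}\quad d_\Omega(x,y)=\tfrac12\bigl(F(x,y)+F(y,x)\bigr).
$$
A discrete group $\Gamma$ of projective transformations {\sl divides} $\Omega$ if it preserves $\Omega$ and the quotient is compact. When $\Gamma$ is torsion free, $d_\Omega$ descends to a locally projective metric on the manifold $\Omega/\Gamma$. Besides the hyperbolic space forms, these manifolds include their deformations by bending~\cite{JM} and manifolds that carry no hyperbolic metric at all~\cite{Kapovich}. In the negatively curved world, Hilbert's own examples turn out to be the only ones.

\begin{maintheorem}{I}\label{thm-I}
Let $M$ be a closed manifold of dimension $n\geq3$ whose fundamental group is infinite and word hyperbolic. If $d$ is a symmetric locally projective metric on $M$, then $M$ is a quotient $\Omega/\Gamma$ of a strictly convex domain and $d$ is a constant multiple of the Hilbert metric.
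\end{maintheorem}

The theorem applies, for instance, to every closed manifold of dimension at least three that admits a Riemannian metric of negative curvature. A strictly convex projective structure is determined by its holonomy, so the solutions depend on finitely many parameters. The statement fails on surfaces, where one may add to a hyperbolic metric the Crofton length of any geodesic current~\cite{Bonahon} without atoms.

Theorem~\ref{thm-I} rests on a result that needs neither symmetry nor positivity. A {\sl weak projective metric} on $\Omega$ is a continuous function $d:\Omega\times\Omega\to\R$ that satisfies $d(x,z)\leq d(x,y)+d(y,z)$, with equality whenever $y$ lies on the segment $xz$.

\begin{maintheorem}{II}\label{thm-II}
Let $\Gamma$ divide a strictly convex domain $\Omega$ of dimension $n\geq3$. Every $\Gamma$-invariant weak projective metric on $\Omega$ has the form
$$
d(x,y)=c_+F(x,y)+c_-F(y,x)+f(y)-f(x),
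$$
where $c_+,c_-\geq0$ and $f$ is a continuous function. All pairs $(c_+,c_-)$ occur.
\end{maintheorem}

Together with Proposition~\ref{developing}, this also describes the asymmetric locally projective metrics on the manifolds of Theorem~\ref{thm-I}.

The closest earlier work is that of \'Alvarez Paiva and Barbosa Gomes~\cite{APBG}, who determined the $C^2$ Finsler solutions on compact Euclidean space forms. There the smoothness cannot be dropped, as an example of Busemann shows~\cite[p.~221]{Busemann:1955}. Continuous solutions with a prescribed group of motions were studied by Busemann and Salzmann~\cite{BS}, and the geodesic rigidity of hyperbolic manifolds among Riemannian metrics is due to Matveev~\cite{Matveev}. In Section~6.1 of~\cite{APBG} the problem is raised for general compact projective manifolds, with the suggestion that reversible $C^2$ solutions with infinite fundamental group are affinely equivalent to space forms. For hyperbolic groups this follows from our classification.

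\begin{maintheorem}{III}\label{thm-III}
Let $M$ be a closed real projective manifold of dimension $n\geq3$ with infinite word-hyperbolic fundamental group. A $C^2$ Finsler metric on $M$ whose geodesics are the projective lines is the sum of a Riemannian metric of constant negative curvature and a closed $1$-form.
\end{maintheorem}

The proofs take place on the space of lines. In Section~\ref{sec-background} we attach to a weak projective metric a closed $2$-form with measure coefficients, and we slice this form by fixing one endpoint of the line. The slices are Hessians of convex functions. Section~\ref{sec-ac} uses Monge--Amp\`ere measures to show that the part of the form which is absolutely continuous in that endpoint comes from the Funk metric. In Section~\ref{sec-singular}, Alberti's rank-one theorem shows that what remains is given by Busemann's construction with a {\sl positive} measure on hyperplanes. Section~\ref{sec-drift} proves that this measure is atomic. The main theorems are assembled in Section~\ref{sec-main}, and Section~\ref{sec-questions} records what is left open.

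\section{Background on divisible convex sets and projective metrics}\label{sec-background}

A domain in $\R P^n$ is {\sl properly convex} if it is bounded and convex in some affine chart. We rely on two results of Benoist.

\begin{theorem}[Benoist~\cite{Benoist:2004,Benoist:2000}]\label{Benoist}
Let $\Gamma$ divide a properly convex domain $\Omega\subset\R P^n$.
\begin{enumerate}
\item The following are equivalent: $\Omega$ is strictly convex; $\partial\Omega$ is $C^1$; $\Gamma$ is word hyperbolic.
\item If $\Omega$ is strictly convex and is not an ellipsoid, then $\Gamma$ is Zariski dense in ${\rm PGL}(n+1,\R)$.
\end{enumerate}
\end{theorem}

Until the end of Section~\ref{sec-drift}, $\Gamma$ divides the strictly convex domain $\Omega$, and $m:=n-1\geq2$. Passing to a subgroup of finite index, we assume $\Gamma$ is torsion free. We let $\Gamma$ act on $V=\R^{n+1}$ by maps of determinant $\pm1$ preserving a convex cone over $\Omega$. For $\xi\in\partial\Omega$, we write $\hat\xi$ for a vector over $\xi$ in the boundary of this cone, and $\xi^*$ for a linear form that is positive on the cone and defines the tangent hyperplane at $\xi$. Both are unique up to positive factors. The notation $A\asymp B$ means that $A/B$ lies between two positive constants.

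\subsection{Adapted charts and sections}
A chart {\sl adapted} to $\eta\in\partial\Omega$ is a system of affine coordinates $(z,t)\in\R^m\times\R$ on the complement of the tangent hyperplane at $\eta$, in which $\eta$ is the point at infinity of the $t$-axis and
$$
\Omega=\{t>\varphi(z)\}.
$$
The function $\varphi=\varphi_\eta$ is $C^1$, strictly convex, superlinear, and defined on all of $\R^m$. The lines through $\eta$ are the vertical lines, and $z$ is a $C^1$ coordinate on $\partial\Omega\setminus\{\eta\}$. Two charts adapted to $\eta$ differ by a map
\begin{equation}\label{change}
(z,t)\longmapsto\bigl(Az+b,\ st+\text{an affine function of }z\bigr),\qquad s>0.
\end{equation}
The {\sl section} with center $z$ and height $r$ is
$$
S(z,r)=\{z':\varphi(z')<\varphi(z)+\nabla\varphi(z)\cdot(z'-z)+r\},
$$
and its {\sl apex} is the point $(z,\varphi(z)+r)\in\Omega$. A section is determined by $\eta$ and its apex. Thus the space of all sections is the unit tangent bundle $S\Omega$, on which $\Gamma$ acts cocompactly. Up to a constant change of speed, the geodesic flow is $(z,r)\mapsto(z,e^{-s}r)$.

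A chart is {\sl normalized} at a section $S$ if $\varphi(0)=0$, $\nabla\varphi(0)=0$, $S=S(0,1)$, and the John ellipsoid of $S\cap(-S)$ is the unit ball. Such a chart is unique up to $O(m)$. Therefore {\sl the functions $\varphi$ that appear in normalized charts form a family $\Fam$ which is compact for locally uniform convergence,} and hence for local $C^1$ convergence. We use this compactness constantly, in the manner of Benz\'ecri~\cite{Benzecri}. For example, $S(0,r)$ shrinks to the origin as $r\to0$ and exhausts $\R^m$ as $r\to\infty$, uniformly over $\Fam$. To {\sl blow up} $\varphi$ at $z$ is to pass to charts normalized at $S(z,r_j)$, with $r_j\to0$, and to extract a limit $\varphi_\infty\in\Fam$.

For a convex function $\psi$, we write $D^2\psi$ for its Hessian, which is a matrix of measures, $\psi_{ef}$ for $D^2\psi(e,f)$, and $\MA(\psi)(E)=|\partial\psi(E)|$ for its Monge--Amp\`ere measure. These measures depend weakly continuously on $\psi$.

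\begin{lemma}\label{doubling}
There is a constant $C$ such that, in every adapted chart,
\begin{enumerate}
\item if $r'\leq r$ and $S(z',r')$ meets $S(z,r)$, then $S(z',r')\subset S(z,Cr)$;
\item each of the measures $\dd z$, $\MA(\varphi)$, and $\varphi_{ee}$ $(e\neq0)$ gives $S(z,2r)$ at most $C$ times the mass of $S(z,r)$.
\end{enumerate}
The same holds for the restriction of $\varphi$ to any affine hyperplane.
\end{lemma}

\begin{proof}
For $\varphi\in\Fam$ and $z\in S(0,1)$, compactness gives $S(z,1)\subset S(0,C)$ and $S(0,1)\subset S(z,C)$. Applying this at a common point of the two sections yields (1). The measures in (2) charge every open set, by strict convexity. For $\varphi\in\Fam$ and $|e|=1$, their masses on $S(0,1)$ and $S(0,2)$ are therefore $\asymp1$. Finally, the restrictions of members of $\Fam$ to linear hyperplanes also form a compact family.
\end{proof}

Consequently the Vitali covering lemma, the weak type $(1,1)$ maximal inequality, and Lebesgue's differentiation theorem hold along sections for each of these measures, with uniform constants (see~\cite[Chapter~I]{Stein}; this use of sections goes back to Caffarelli and Guti\'errez~\cite{CG}). In particular, a Radon measure that is bounded by one of these measures on every section is bounded by a multiple of it on every Borel set.

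\subsection{The Hilbert $2$-form of a continuous metric}
Let $\Lines$ be the manifold of oriented lines that meet $\Omega$. We regard $L\in\Lines$ as a plane in $V$, so that $T_L\Lines={\rm Hom}(L,V/L)$. A symmetric bilinear form $q$ on $V/L$ and a positive basis $e_0,e_1$ of $L$ define the alternating form
\begin{equation}\label{polar}
\tilde q(A,B)=q(Ae_0,Be_1)-q(Be_0,Ae_1).
\end{equation}
Changing the basis multiplies $\tilde q$ by a positive number.

\begin{definition}
A {\sl positive form} is a closed $2$-form on $\Lines$ with measure coefficients that can be written $\omega=\tilde q_L\,|\omega|$, where $|\omega|$ is a positive Radon measure and each $q_L$ is positive semidefinite. We use a fixed Euclidean structure on $V$ to normalize $e_0\wedge e_1$, the volume of $\Lines$, and the trace of $q_L$, which we take to be one.
\end{definition}

For example, a hyperplane $H=\ker\hat h$ that meets $\Omega$ defines the positive form
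\begin{equation}\label{wall}
\omega_H=\delta_0\bigl(\hat h(e_0)\bigr)\,\delta_0\bigl(\hat h(e_1)\bigr)\ \dd\hat h(e_0)\wedge\dd\hat h(e_1),
\end{equation}
where $\delta_0$ is the Dirac function and $e_0,e_1$ is any $C^1$ field of positive bases. This is the current of integration over the lines contained in $H$.

For smooth metrics the following construction is known~\cite{AP:2005,APBG}.

\begin{lemma}\label{form}
Every weak projective metric $d$ defines a positive form $\omega_d$, which depends linearly and projectively equivariantly on $d$. If $\omega_d=\omega_{d'}$, then $(d-d')(x,y)=f(y)-f(x)$ for a continuous function $f$, and conversely. Moreover, $\omega_d-c\,\omega_H$ is not positive for any hyperplane $H$ meeting $\Omega$ and any $c>0$.
\end{lemma}

\begin{proof}
Suppose first that $d$ is smooth off the diagonal. A point $y$ strictly between $x$ and $z$ minimizes $d(x,\cdot)+d(\cdot,z)$, so
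\begin{equation}\label{variation}
\partial_2d(x,y)+\partial_1d(y,z)=0.
\end{equation}
Hence the covector $\partial_1d(x,y)=:\alpha(x,L)$ depends only on $x$ and the oriented line $L=xy$, and the total differential of $d$ is $\alpha(x,L)\dd x-\alpha(y,L)\dd y$. The closed form $\dd(\alpha(x,L)\dd x)=\dd(\alpha(y,L)\dd y)$ annihilates the motions of both $x$ and $y$ along $L$. It therefore descends to a form $\omega_d$ on $\Lines$.

Take affine coordinates in which a given line crosses $\R^m\times\{0\}$ and then $\R^m\times\{1\}$ inside $\Omega$. Parametrize nearby lines by their crossing points $(a,0)$ and $(b,1)$, and put $U(a,b)=d((a,0),(b,1))$. Then
\begin{equation}\label{mixed}
\omega_d=\sum Q_{ij}\,\dd a_i\wedge\dd b_j,\qquad Q_{ij}=-\frac{\partial^2U}{\partial a_i\partial b_j}.
\end{equation}
By construction $\omega_d$ vanishes on the family of lines through any point of $\Omega$. Taking the families $a+b={\rm const}$, we see that $Q$ is symmetric. The diagonals of a parallelogram cross, so the triangle inequality gives
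$$
U(a,b+e)+U(a+e,b)\geq U(a,b)+U(a+e,b+e),
$$
and hence $Q\geq0$.

A general $d$ is, on relatively compact convex subsets, a uniform limit of the averages $\int d(gx,gy)\chi(g)\,\dd g$, where $\chi$ is a smooth bump near the identity of the projective group. These are weak projective metrics, and they are smooth off the diagonal because the group is transitive on pairs of distinct points. By~\eqref{mixed} their forms converge as distributions, and the limit is given by~\eqref{mixed} in every chart. A positive semidefinite matrix of distributions is a matrix of measures, so $\omega_d$ is a positive form.

If $\omega_d=\omega_{d'}$, the mixed second derivatives of $E=d-d'$ vanish off the diagonal. Then $E(x,y)-E(x',y)$ is locally constant in $y$ outside the segment $xx'$, and therefore constant. Since $E(x,x)=0$, we get $E(x,y)=f(y)-f(x)$. The converse is clear from~\eqref{mixed}.

Finally, choose the coordinates so that the lines in $H$ are given by $a_1=b_1=0$. On a bounded set, the $Q_{11}$-mass of $\{|a_1|,|b_1|<\epsilon\}$ is bounded by an integral of second differences of $U$. It tends to zero with $\epsilon$ because $U$ is continuous. This proves the last assertion.
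\end{proof}

We write $\omega_+$ and $\omega_-$ for the forms of $F(x,y)$ and $F(y,x)$. If $x\mapsto\hat x$ lifts $\Omega$ to a bounded affine slice of the cone, then
\begin{equation}\label{Funk}
F(x,y)=\max_{\xi\in\partial\Omega}\log\frac{\xi^*(\hat x)}{\xi^*(\hat y)},
\end{equation}
and for $x\neq y$ the maximum is attained only at the forward endpoint of the line $xy$. Another continuous lift changes~\eqref{Funk} by a term $f(y)-f(x)$ (compare~\cite{Faifman}). Hence $\omega_\pm$ are $\Gamma$-invariant.

\subsection{Slices}
Sending a line to its backward and forward endpoints $(\eta,\xi)$ is a $C^1$ diffeomorphism from $\Lines$ to the set of pairs of distinct boundary points. Such diffeomorphisms preserve closed forms with measure coefficients. The {\sl $\eta$-marginal} and the {\sl $\xi$-marginal} of a positive form $\omega$ are the projections to $\partial\Omega$ of a finite measure equivalent to $|\omega|$. Only their null sets matter. If $\iota$ reverses the orientation of lines, then $\omega\mapsto-\iota^*\omega$ preserves positivity, exchanges the marginals, and exchanges $\omega_+$ and $\omega_-$.

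Let $u$ and $w$ be local $C^1$ coordinates for $\eta$ and $\xi$. By~\eqref{polar}, a positive form has only mixed terms: $\omega=\sum\omega_{ij}\,\dd u_i\wedge\dd w_j$. The equation $\dd\omega=0$ therefore splits into
\begin{equation}\label{closed}
\partial_{w_k}\omega_{ij}=\partial_{w_j}\omega_{ik}\quad\text{and}\quad\partial_{u_k}\omega_{ij}=\partial_{u_i}\omega_{kj}.
\end{equation}
Given a measure $\sigma$ on $\partial\Omega$ with respect to which the $\eta$-marginal is absolutely continuous, we disintegrate $\omega_{ij}=\sigma(\dd u)\,\theta^\eta_{ij}(\dd w)$ and call $\theta^\eta$ the {\sl slice} at $\eta$. In a chart adapted to $\eta$, we express the slice in the coordinates $u=z/t$ near $\eta$ and $w=z$.

\begin{lemma}\label{slices}
For $\sigma$-almost every $\eta$, the slice is the Hessian of a convex function $\psi_\eta$ on $\R^m$. The form $\omega_+$ has an absolutely continuous $\eta$-marginal, and its slices with respect to $\dd u$ are $D^2\varphi_\eta$.
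\end{lemma}

\begin{proof}
Use the lifts $\hat\eta=(u,1,o(u))$ and $\hat\xi=(z,\varphi(z),1)$. At $u=0$, the vectors $\partial_{u_i}\hat\eta$ and $\partial_{z_i}\hat\xi$ agree modulo $L$. By~\eqref{polar}, $\theta^\eta$ is then symmetric and positive semidefinite. By the first equation in~\eqref{closed}, its rows are closed for almost every $\eta$. So it is the Hessian of a convex function.

By~\eqref{mixed} and~\eqref{Funk}, $\omega_+$ is the exterior derivative of $\xi^*(\dd\hat x)/\xi^*(\hat x)$, where $x=(a,0)$. Write $\hat x=s\hat\eta+s'\hat\xi$. Since $\xi^*(\hat\xi)=0$ and $\xi^*(\dd\hat\xi)=0$, this $1$-form equals $\xi^*(\dd\hat\eta)/\xi^*(\hat\eta)+\dd\log s$. For fixed $\eta$, in an adapted chart, the first term is $-\sum\partial_i\varphi(z)\,\dd u_i$. Its coefficients have locally bounded variation in $\xi$, locally uniformly in $\eta$. Differentiating in $\xi$ gives the assertion.
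\end{proof}

Under the change of chart~\eqref{change}, $u$ becomes $Au/s$ to first order. Hence, when slices are taken with respect to $\dd u$, {\sl the function $\psi_\eta$ transforms exactly as $\varphi_\eta$ does, modulo affine functions.} For the same reason
$$
\lambda=\dd u\otimes\MA(\varphi_\eta)
$$
is a well-defined Radon measure on $\Lines$, since its two factors are multiplied by $|\det A|s^{-m}$ and $s^m|\det A|^{-1}$. The construction of $\lambda$ is projectively natural and applies to every strictly convex $C^1$ domain.

\section{Absolutely continuous case}\label{sec-ac}

Choose a Lebesgue-null set $N\subset\partial\Omega$ carrying the singular part of the $\eta$-marginal of a positive form $\omega$, and let $\omega^{ac}$ be the restriction of $\omega$ to $\{\eta\notin N\}$. We do not know in advance that $\omega^{ac}$ is closed, but Lemma~\ref{slices} still describes its slices.

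\begin{theorem}\label{ac}
If $\omega$ is a $\Gamma$-invariant positive form, then $\omega^{ac}=c_+\omega_+$ for some $c_+\geq0$.
\end{theorem}

We prepare the proof with two lemmas. The first is the standard Hopf argument; the measure in it is a Sinai--Ruelle--Bowen measure (see~\cite{FK}).

\begin{lemma}\label{Hopf}
The finite measure $\lambda\otimes\dd r/r$ on $S\Omega/\Gamma$ is ergodic for the geodesic flow. Equivalently, $\Gamma$ acts ergodically on $(\Lines,\lambda)$.
\end{lemma}

\begin{proof}
The map $\xi\mapsto\nabla\varphi_\eta$ is the Gauss map to the boundary of the dual domain, followed by the projection from $\eta^*$. The dual domain is strictly convex and $C^1$, so this projection is a $C^1$ diffeomorphism. Thus the null sets of $\MA(\varphi_\eta)$ in $\partial\Omega$ do not depend on $\eta$, and $\lambda$ is equivalent to a product measure.

Lines with a common endpoint are asymptotic, because the Hilbert distance from $(z,t)$ to $(z',t)$ tends to zero as $t\to\infty$. So the backward Birkhoff average of a continuous function depends only on $\eta$, and the forward one only on $\xi$. The two agree almost everywhere, and Fubini's theorem makes them constant.
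\end{proof}

The second lemma refines Benoist's theorem~\cite{Benoist:2004} that the curvature of $\partial\Omega$ is concentrated on a null set unless $\Omega$ is an ellipsoid. It uses the following result.

\begin{theorem}[Alberti~\cite{Alberti}]\label{Alberti}
Let $B$ be a map of locally bounded variation from an open subset of $\R^m$ to $\R^k$, and let $D^sB$ be the singular part of its derivative. The density of $D^sB$ with respect to $|D^sB|$ has rank one $|D^sB|$-almost everywhere.
\end{theorem}

\begin{lemma}\label{curvature}
Suppose $\Omega$ is not an ellipsoid. In every adapted chart, $D^2\varphi=k\otimes k\,\Delta\varphi$ for a measurable field of unit covectors $k$, and the measures $\varphi_{ee}$ with $e\neq0$ all have the same null sets as $\Delta\varphi$.
\end{lemma}

\begin{proof}
Suppose that some $\varphi_{ee}$ has a nonzero absolutely continuous part. Differentiation along sections gives a point $z$ and a number $c>0$ with
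$$
|\varphi_{ee}-c\,\dd z|(S(z,r))=o(|S(z,r)|).
$$
Blow up at $z$, rescaling $e$ to unit length in each chart. The second derivative of $\varphi_\infty$ in the limit direction is constant. In suitable coordinates,
$$
\varphi_\infty(s,z')=c's^2+s\,a(z')+b(z').
$$
Convexity in $z'$ for every $s\in\R$ forces $a$ to be affine. The translations in $s$ therefore lift to a one-parameter group of affine automorphisms of the epigraph. So the automorphism group of $\Omega$ has a nonzero Lie algebra. This algebra is normalized by $\Gamma$, and by Theorem~\ref{Benoist} it is all of $\mathfrak{sl}(n+1,\R)$, which is absurd. Hence $D^2\varphi$ is singular, and Alberti's theorem applied to $\nabla\varphi$ provides $k$.

Suppose next that $\varphi_{ee}(Z)=0<\varphi_{ff}(Z)$ for a Borel set $Z$ and nonzero vectors $e,f$. For sections $S$ shrinking to a $\varphi_{ff}$-density point of $Z$, the Cauchy--Schwarz inequality gives
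$$
|\varphi_{ef}|(S)^2\leq\varphi_{ee}(S)\,\varphi_{ff}(S\setminus Z)=o\bigl(\varphi_{ee}(S)\,\varphi_{ff}(S)\bigr).
$$
Blowing up, we find an adapted chart and unit vectors, again called $e$ and $f$, for which $\varphi_{ef}=0$. That is, $k(e)k(f)=0$ almost everywhere for $\Delta\varphi$.

Now $D^2\varphi$ is the second fundamental form $-\langle\dd\xi^*,\dd\hat\xi\rangle$ of $\partial\Omega$, which is projectively invariant up to a positive continuous factor. Its kernel at $\xi$ defines a projective subspace $\ell(\xi)$ of dimension $n-2$ tangent to $\partial\Omega$. The essential range of $\ell$ with respect to $\Delta\varphi$ is thus a nonempty $\Gamma$-invariant subset of the Grassmannian. If $k(e)=0$ at $\xi$, then $\ell(\xi)$ contains the point at infinity $[e:\partial_e\varphi:0]$, so it meets the fixed line joining $\eta$ to $[e:0:0]$. Every member of the essential range therefore meets one of two fixed lines. This is a proper algebraic condition, in contradiction with the Zariski density of $\Gamma$.
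\end{proof}

\begin{proof}[Proof of Theorem~\ref{ac}]
The slices of $\omega^{ac}$ with respect to $\dd u$ give a measurable, $\Gamma$-equivariant family of convex functions $\psi=\psi_\eta$, defined for Lebesgue-almost every $\eta$. We must show that $D^2\psi=c_+D^2\varphi$. Put $\mu=\MA(\varphi)$ and $\tilde\mu=\MA(\varphi+\psi)$.

\smallskip\noindent{\it Step 1: $\tilde\mu=c\mu$ for a constant $c$ independent of $\eta$.}
The ratio
$$
R(z,r)=\tilde\mu(S(z,r))/\mu(S(z,r))
$$
is a finite measurable function on $S\Omega/\Gamma$. By Lemma~\ref{doubling}, the set of centers $z'$ for which $S(z',r')$ contains a given point $p$ lies between $S(p,r'/C)$ and $S(p,Cr')$, and for these centers $\mu(S(z',r'))\asymp\mu(S(p,r'))$. Fubini's theorem then gives, for all sufficiently small $r'$,
\begin{equation}\label{Fubini}
C^{-1}\tilde\mu(S(z,r/2))\leq\int_{S(z,r)}R(z',r')\,\dd\mu(z')\leq C\tilde\mu(S(z,Cr)).
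\end{equation}
Average this over $r'=e^{-s}r$, with $s$ in a long interval. By Lemma~\ref{Hopf}, the averages of $R$ converge almost everywhere to its mean $\bar R\in[0,\infty]$. Fatou's lemma and the upper bound in~\eqref{Fubini} show that $\bar R$ is finite. The averages then converge in $L^1$. Along a subsequence they converge in $L^1_{\rm loc}(\mu)$ for almost every $\eta$ and $r$, and the lower bound gives $\tilde\mu(S(z,r/2))\leq C\bar R\,\mu(S(z,r))$.

By doubling and the covering lemma, $\tilde\mu\leq C'\mu$. The density $\dd\tilde\mu/\dd\mu$ is a $\Gamma$-invariant function on $(\Lines,\lambda)$, and so it is constant.

\smallskip\noindent{\it Step 2: $D^2\psi\leq CD^2\varphi$.}
Work in a chart normalized at an arbitrary section, and let $\Phi=\varphi+\psi$. The set $E=\partial\Phi\bigl(\overline{S(0,2)}\bigr)$ is connected. If $z\in\overline{S(0,2)}$ and $p\in\partial\Phi(z)$, then
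$$
\Phi(z')-\Phi(z)-p\cdot(z'-z)\geq1\quad\text{for }z'\in\partial S(z,1).
$$
Hence $\partial\Phi(S(z,1))$ contains a ball of fixed radius about $p$. A fixed neighborhood of $E$ is therefore contained in $\partial\Phi(S(0,C))$, whose volume is bounded by Step~1. Since $E$ is connected, its diameter is bounded. It follows that
$$
\psi_{ee}(S(0,1))\leq C|e|^2\leq C'\varphi_{ee}(S(0,1)).
$$
The section was arbitrary, so the covering lemma gives the claim.

\smallskip\noindent{\it Step 3: ellipsoids.}
Use the charts in which $\varphi=|z|^2$. By Step~2, $D^2\psi$ is a bounded function. It defines a matrix-valued function on the orthonormal frame bundle of the hyperbolic manifold $\Omega/\Gamma$, and this function is invariant under the frame flow. By Moore's theorem~\cite{Moore}, the frame flow is ergodic on each component of that bundle. So the matrix is constant on components and commutes with $SO(m)$. Being symmetric, it is a constant multiple of the identity.

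\smallskip\noindent{\it Step 4: all other domains.}
By Step~2 and Lemma~\ref{curvature}, $D^2\psi=g\,D^2\varphi$ for a bounded scalar function $g\geq0$. Fix $e\neq0$ and blow up at a Lebesgue point $z$ of $g$ with respect to $\varphi_{ee}$. After subtracting affine functions and passing to a subsequence, the rescaled functions $\psi$ converge to some $\psi_\infty$, and the rescaled unit vectors $e$ to some $e'$. In the limit,
$$
0\leq D^2\psi_\infty\leq CD^2\varphi_\infty\quad\text{and}\quad(\psi_\infty)_{e'e'}=g(z)\,(\varphi_\infty)_{e'e'}.
$$
Lemma~\ref{curvature}, applied now to $\varphi_\infty$, gives $D^2\psi_\infty=g(z)D^2\varphi_\infty$. The equation of Step~1 also passes to the limit, where it reads $(1+g(z))^m=c$. Thus $g=c^{1/m}-1$ almost everywhere for $\varphi_{ee}$, and hence for $\Delta\varphi$.
\end{proof}

\section{Singular forms and Busemann's construction}\label{sec-singular}

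A positive Radon measure $\nu$ on the space of hyperplanes that meet $\Omega$ defines the positive form $\omega_\nu=\int\omega_H\,\dd\nu(H)$. This is Busemann's construction at the level of $2$-forms. The form determines $\nu$, because the kernel of $q_L$ is $H/L$. The results of this section make no use of $\Gamma$.

\begin{lemma}\label{ridge}
If the $\eta$-marginal $\sigma$ of a positive form is singular, then for $\sigma$-almost every $\eta$ the function $\psi_\eta$ is, up to an affine function, a convex function of a single linear coordinate.
\end{lemma}

\begin{proof}
Work on a product of two disjoint coordinate patches of $\partial\Omega$. For an index $j$ and a test function $\chi(w)$, consider the vector $v(\eta)=\bigl(\int\chi\,\theta^\eta_{ij}\bigr)_{i=1}^m$. By the second equation in~\eqref{closed}, $v\sigma$ is the gradient of a function of locally bounded variation. Alberti's theorem, applied to a pair of such functions, shows that any two of these vectors are linearly dependent at $\sigma$-almost every point.

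Let the patches and the test functions run through suitable countable families. We conclude that, for almost every $\eta$, the measures $\sum_ie_i\theta^\eta_{ij}$ vanish for all $j$ and all $e$ in some hyperplane. For those $e$, the derivative $\partial_e\psi_\eta$ is constant.
\end{proof}

\begin{theorem}\label{Crofton}
A positive form whose two marginals are singular equals $\omega_\nu$ for a unique positive Radon measure $\nu$.
\end{theorem}

\begin{proof}
By Lemma~\ref{ridge}, $q_L$ has rank one almost everywhere, so it determines a hyperplane $H(L)\supset L$. Disintegrate $|\omega|=\int n_H\,\dd\nu_0(H)$ along this map. Write $\partial H$ for $H\cap\partial\Omega$, which is a $C^1$ sphere of dimension $n-2\geq1$. Formula~\eqref{wall} shows that $|\omega_H|=p_H(\eta,\xi)\,\dd\eta\,\dd\xi$ on pairs of distinct points of $\partial H$, with $p_H$ positive and continuous. It also shows that the slice of $\omega_H$ at any $\eta\in\partial H$ is a multiple of $D^2|h|$, where $h(z)=0$ is the equation of $H$.

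A convex function of one coordinate is, up to an affine function, a superposition of functions $|h|$ with parallel zero sets. By Lemma~\ref{ridge}, the conditional measures of $|\omega|$ given $(\eta,H)$ are therefore proportional to $p_H(\eta,\xi)\,\dd\xi$. The same is true with the endpoints exchanged. Thus, for almost every $H$, there are measures $\alpha$ and $\beta$ on $\partial H$ such that
$$
p_H^{-1}n_H=\alpha(\dd\eta)\,\dd\xi=\dd\eta\,\beta(\dd\xi)
$$
off the diagonal. On any two disjoint open sets, $\alpha$ and $\beta$ must then be one and the same multiple of Lebesgue measure. Any two small open sets are disjoint from a third, so the multiple is a constant $c(H)$. Hence $n_H=c(H)|\omega_H|$, and we take $\nu=c\,\nu_0$. This measure is locally finite because $|\omega|$ is.
\end{proof}

\section{Invariant measures on the space of hyperplanes}\label{sec-drift}

\begin{theorem}\label{drift}
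Let $\nu$ be a $\Gamma$-invariant positive Radon measure without atoms on the hyperplanes that meet $\Omega$. If both marginals of $\omega_\nu$ are singular, then $\nu=0$.
\end{theorem}

For ellipsoids this follows from Ratner's classification of invariant measures~\cite{Ratner}. In general there is no unipotent flow, but her idea of letting two nearby generic points drift apart can still be carried out, with sections in the role of pieces of horospheres. As in the work of Lindenstrauss~\cite{Lindenstrauss} and of Benoist and Quint~\cite{BQ}, the drift yields translation invariance of a conditional measure. Here that measure is the second derivative of the function of one variable in Lemma~\ref{ridge}.

For the rest of the section we assume that $\nu\neq0$ satisfies the hypotheses of the theorem.

\subsection{A foliated space}
Let $Y$ be the space of triples $y=(\eta,\xi,h)$, where $(\eta,\xi)\in\Lines$ and $h=\hat h/\eta^*$ for a nonzero linear form $\hat h$ vanishing on the line $\eta\xi$. In a chart adapted to $\eta$, $h$ is a nonconstant affine function of $z$. Put $H=\ker\hat h$. Let $S(y)$ be the section centered at $\xi$ on which $\sup|h|=1$, and let $x(y)$ be its apex. The map $x:Y\to\Omega$ is proper and equivariant, so $Y/\Gamma$ is compact. A chart {\sl normalized at $y$} is one normalized at $S(y)$; in it $|\nabla h|\asymp1$.

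The {\sl leaf} $W(y)$ consists of the triples with the same $\eta$ and $h$ as $y$. We identify it with the affine hyperplane $\{h=0\}\subset\R^m$, and give it the sections and the Monge--Amp\`ere measure $\mu$ of the restriction of $\varphi$. We set $P(y)=S(y)\cap W(y)$.

Let $\lambda_H$ be the measure $\lambda$ of the domain $H\cap\Omega$. Multiplying $\dd\nu(H)\,\dd\lambda_H(\eta,\xi)$ by the Haar measure of the scalings of $h$, we obtain a $\Gamma$-invariant Radon measure $\mm$ on $Y$. It is invariant under these scalings, and its conditional measures on the leaves are multiples of $\mu$. We measure $\Gamma$-invariant sets in the quotient, and normalize so that $\mm(Y/\Gamma)=1$.

\begin{lemma}\label{maximal}
Let $B\subset Y$ be a $\Gamma$-invariant Borel set and let $\epsilon>0$. The set of points $y$ that are the center of a section $P$ of $W(y)$ with $\mu(B\cap P)>\epsilon\mu(P)$ has measure at most $C\mm(B)/\epsilon$, where $C$ is independent of $B$ and $\epsilon$.
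\end{lemma}

\begin{proof}
First allow only sections $P\subset P(y)$. Choose a compact set $D$ that projects onto $Y/\Gamma$, and a compact set $D'$ containing $P(y)$ for all $y\in D$. Apply the maximal inequality to $B\cap D'$ on each leaf and integrate over the leaves. This gives the bound in the restricted case.

The map $h\mapsto h/T$ preserves $\mm$ and carries sections of leaves to sections of leaves. So the same bound holds when we allow all sections contained in $P(\eta,\xi,h/T)$. Let $T\to\infty$.
\end{proof}

We shall need to compare $\mu$ on different leaves. Given lifts $\hat\eta,\eta^*,\hat h$, compute $\mu$ in volume-preserving linear coordinates $(z,t,s)$ on $V$ with $\hat\eta=(0,1,0)$, $\eta^*=s$, and $\hat h=z_1$. The result does not depend on the choice of such coordinates. Fix also a continuous, $\Gamma$-equivariant family of Euclidean norms $\|\cdot\|_x$ on $V$ and $V^*$, indexed by $x\in\Omega$. By cocompactness, $\|\cdot\|_x$ is uniformly comparable to a multiple of the standard norm in any normalized chart with apex $x$, and it changes by a bounded factor when $x$ moves a bounded Hilbert distance.

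\begin{lemma}\label{mass}
There are exponents $k_1,k_2,k_3$ such that every section $P$ of a leaf, with apex $x$, satisfies
$$
\mu(P)\asymp\|\hat\eta\|_x^{k_1}\,\|\eta^*\|_x^{k_2}\,\|\hat h\|_x^{k_3}.
$$
\end{lemma}

\begin{proof}
Rescaling the three lifts rescales the coordinates diagonally, and so multiplies $\mu$ by a product of fixed powers of the three factors. With these powers as exponents, the quotient of the two sides is independent of the lifts. It is a $\Gamma$-invariant function on a cocompact space, and it is locally bounded above and below.
\end{proof}

\subsection{The drift}

\begin{proof}[Proof of Theorem~\ref{drift}]
\noindent{\it Step 1: a good set.}
The measures $\mm$ and $|\omega_\nu|$ induce the same null sets on the pairs $(\eta,H)$. By Lemma~\ref{ridge}, for $\mm$-almost every $y$ we therefore have $\psi_\eta=f(h)$ up to an affine function, with $0$ in the support of $f''$. Let $\rho_y$ be the multiple of $f''$ for which $\int(1-|s|)_+\,\dd\rho_y(s)=1$. This measure on $\R$ is defined on a $\Gamma$-invariant conull union of leaves. It is constant along leaves and invariant under $\Gamma$. We may also assume that it is singular, because the $\xi$-marginal is.

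Call $\theta\in\R$ a {\sl period} of $\rho_y$ if the translate of $\rho_y$ by $\theta$ is proportional to $\rho_y$. The periods form a closed subgroup of $\R$. A measure that is quasi-invariant under all translations is not singular, so this subgroup is discrete.

Let $\epsilon>0$ be small; how small will depend only on the constants in Lemma~\ref{maximal} and Step~5. By Lusin's theorem, there are a closed $\Gamma$-invariant set $K$ with $\mm(K)>1-\epsilon^2$ and a number $\delta\in(0,1)$ such that $y\mapsto\rho_y$ is defined and continuous on $K$, and
\begin{equation}\label{noperiod}
\text{no $\rho_y$ with $y\in K$ has a period $\theta$ with $0<|\theta|\leq\delta$.}
\end{equation}
By Lemma~\ref{maximal}, there is a compact set $K_0\subset K$ of positive measure such that
\begin{equation}\label{dense}
\mu(P\setminus K)\leq\epsilon\mu(P)\quad\text{for every section $P$ of a leaf with center in $K_0$.}
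\end{equation}

\smallskip\noindent{\it Step 2: two nearby points.}
Let $y_\infty$ lie in the support of $\mm|_{K_0}$. Near $\eta_\infty$, take $C^1$ coordinates $(u_1,u')$ on $\partial\Omega$ with $u_1=\hat h_\infty(\hat\eta)$. For $H$ near $H_\infty$, the sphere $\partial H$ is locally a graph over $u'$; call its points $\eta(H,u')$.

Fix a small compact neighborhood of $y_\infty$. The pairs $(H,u')$ coming from points of $K_0$ in this neighborhood have positive $\nu\otimes\dd u'$-measure. By Fubini's theorem, a set of triples $(H,H',u')$ of positive $\nu\otimes\nu\otimes\dd u'$-measure has both $(H,u')$ and $(H',u')$ of this kind. Almost all of them satisfy $H\neq H'$, since $\nu$ has no atoms. Almost all of them then satisfy $\eta(H,u')\neq\eta(H',u')$, since $\partial H\cap\partial H'$ is null in $\partial H$.

The $u_1$-curves are uniformly transverse to $H'$, while $\eta^*$ vanishes to first order along $\partial\Omega$ at $\eta$. Shrinking the neighborhood, we thus obtain two sequences $y=(\eta,\xi,h)$ and $y'=(\eta',\xi',h')$ in $K_0$, both converging to $y_\infty$, such that
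\begin{equation}\label{selection}
\kappa:=\hat h'(\hat\eta)\neq0\quad\text{and}\quad\eta^*(\hat\eta')=o(\kappa).
\end{equation}
We suppress the index of the sequences, and all limits below are taken along them. We work in charts normalized at $y$, with $\eta^*=1$ and $\hat\eta=(0,1,0)$, so that linear forms become affine functions and $\hat h=h$. The lifts for $y'$ are chosen so that their differences from those for $y$ tend to zero.

Define $\tau$ by
$$
\sup\{|\hat h'(p)|:p\in H\cap\Omega,\ t(p)<\tau\}=\delta.
$$
It exists because $\kappa=\partial_t\hat h'\neq0$, and it tends to infinity because $\hat h'-h\to0$. Looking at the $t$-axis, we see that $|\kappa|\tau\leq2\delta$. The $t$-coordinate of $\eta'$ is $t'=(1+o(1))/\eta^*(\hat\eta')$. So~\eqref{selection} gives
\begin{equation}\label{scales}
\tau\to\infty\quad\text{and}\quad\tau/t'\to0.
\end{equation}

\smallskip\noindent{\it Step 3: comparison of $\eta$ and $\eta'$.}
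We claim that, uniformly for $x\in\Omega$ with $t(x)\leq2\tau$,
\begin{equation}\label{same-eta}
\|\eta'^*-\eta^*\|_x=o(\|\eta^*\|_x)\quad\text{and}\quad\|\hat\eta'-\hat\eta\|_x=o(\|\hat\eta\|_x).
\end{equation}
Consider the ratios $\eta'^*(p)/\eta^*(p)$ for $p\in\overline\Omega$, and $\zeta^*(\hat\eta')/\zeta^*(\hat\eta)$ for $\zeta\in\partial\Omega$. Their values at $\xi$ tend to $1$. In the chart normalized at $S(0,t')$, the point $\eta'$ has height one, whereas by~\eqref{scales} the cap $\overline\Omega\cap\{t\leq R\tau\}$ shrinks to $\xi$ for every fixed $R$. By the compactness of $\Fam$, both ratios tend to $1$ uniformly on this cap.

The function $\log t=\log(\xi^*/\eta^*)$ is $2$-Lipschitz for the Hilbert metric. So, for a suitable $R$, the cap contains the unit Hilbert ball about $x$, and the first estimate follows. In charts adapted to $\eta$ and normalized with apex $x$, it says that the tangent hyperplane at $\eta'$ converges to the one at $\eta$. By strict convexity, $\eta'$ converges to $\eta$ in these charts. Evaluating the second ratio at the other endpoint $\zeta$ of the line $\eta x$ fixes the scale of the lift, and gives the second estimate.

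\smallskip\noindent{\it Step 4: comparison of $h$ and $h'$.}
Call the chart normalized at $S(0,\tau)$ the {\sl large chart}, and let $x_\tau$ be its apex. In it $|\nabla h|\to\infty$. Write
$$
\hat h'=\beta h+g,
$$
where the affine function $g$ agrees with $\hat h'$ on $H$ and is constant in the direction orthogonal to $H$. By the definition of $\tau$, the coefficients of $g$ in the large chart are $O(\delta)$.

In the original chart there is a bounded horizontal vector along which $h$ has slope $1$, and along it the slope of $\hat h'$ tends to $1$. In the large chart this vector tends to zero. Hence $\beta\to1$, and
\begin{equation}\label{large}
\|\hat h'-\hat h\|_{x_\tau}=o(\|\hat h\|_{x_\tau}).
\end{equation}

Let $P=S(0,\tau)\cap W(y)$, and for $w=(\eta,\zeta,h)\in P$ put $g(w)=g(\zeta)$. Then $\sup_P|g|=\delta$, because the extreme points of the closure of $H\cap\Omega\cap\{t<\tau\}$ lie on $\partial\Omega$. Since $|\nabla h|\to\infty$, the height of $S(w)$ in the large chart tends to zero. By strict convexity, Hilbert balls of bounded radius about $x(w)$ then shrink to $\zeta$ in that chart, and $g=g(w)+o(1)$ on them. Consequently
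\begin{equation}\label{small}
\hat h'=h+g(w)+o(1)\quad\text{in charts normalized at $w$, uniformly in $w\in P$.}
\end{equation}

\smallskip\noindent{\it Step 5: good points on both leaves.}
The constants in this step are independent of $\epsilon$, $K$, and $\delta$, and the estimates hold for all sufficiently late terms of the sequences. We write $\mu$ and $\mu'$ for the measures on $W(y)$ and $W(y')$ defined by our lifts.

By~\eqref{same-eta} and~\eqref{large}, in the large chart $\eta'$, $\xi'$, and $H'$ approach $\eta$, $\xi$, and $H$. So $W(y')$ has a section $P'$, centered at $y'$ and with apex at bounded distance from $x_\tau$, that contains all points of $\partial H'$ with $t\leq2\tau$. Lemma~\ref{mass} gives $\mu'(P')\asymp\mu(P)$.

By~\eqref{same-eta} and~\eqref{small}, for each $w\in P$ there is a point $w'\in W(y')$ with $x(w')$ at bounded distance from $x(w)$. Lemma~\ref{mass} gives $\mu'(P(w'))\asymp\mu(P(w))$. In the large chart $P(w')$ shrinks to the forward endpoint of $w$, so $P(w')\subset P'$.

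In the large chart, the restrictions of $g/\delta$ to $H$ range over a compact family of affine functions with $\sup_P|g/\delta|=1$. Hence $|g|\geq\delta/2$ on a subset of $P$ of measure at least $c_0\mu(P)$, with $c_0>0$. If $\epsilon<c_0/2$, then~\eqref{dense} shows that
$$
G=\{w\in P\cap K:|g(w)|\geq\delta/2\}\quad\text{satisfies}\quad\mu(G)\geq\tfrac12c_0\,\mu(P).
$$

If $P(w_1')$ meets $P(w_2')$, then $x(w_1')$ and $x(w_2')$ are a bounded distance apart, and so $x(w_1)$ and $x(w_2)$ are within some fixed distance $C_1$. Choose a maximal family $w_i\in G$ whose apexes are more than $C_1$ apart. The sets $P(w_i')$ are disjoint. Moreover, $G$ is covered by the sections obtained from the $P(w_i)$ by multiplying their heights by a fixed constant. By doubling,
$$
\sum_i\mu'(P(w_i'))\geq c_1\sum_i\mu(P(w_i))\geq c_2\,\mu(G)\geq c_3\,\mu'(P').
$$
If $\epsilon<c_3$, then~\eqref{dense} applied to $P'$ shows that one of the sets $P(w_i')$ meets $K$. We have found $w\in G$ and $w''\in K\cap W(y')$ whose apexes are a bounded distance apart.

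\smallskip\noindent{\it Step 6: the contradiction.}
Move the pair $(w,w'')$ into a compact set by elements of $\Gamma$, and pass to a convergent subsequence. By~\eqref{same-eta} and~\eqref{small}, the limits are points of $K$ of the form
$$
\bar w=(\bar\eta,\bar\xi,\bar h)\quad\text{and}\quad\bar w''=(\bar\eta,\bar\xi'',\bar h+\theta),\qquad\delta/2\leq|\theta|\leq\delta.
$$
By definition, $\rho_{\bar w''}$ is proportional to the translate of $\rho_{\bar w}$ by $\theta$. On the other hand, $\rho_w=\rho_y$ and $\rho_{w''}=\rho_{y'}$ both converge to $\rho_{y_\infty}$. Continuity on $K$ gives $\rho_{\bar w}=\rho_{\bar w''}$. So $\theta$ is a period of $\rho_{\bar w}$, contrary to~\eqref{noperiod}.
\end{proof}

\section{Main theorems and applications}\label{sec-main}

The three preceding sections combine into a description of all invariant positive forms.

\begin{theorem}\label{forms}
Let $\Gamma$ divide a strictly convex domain $\Omega$ of dimension $n\geq3$. Every $\Gamma$-invariant positive form can be written as
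$$
\omega=c_+\omega_++c_-\omega_-+\sum_ic_i\,\omega_{H_i},
$$
with $c_\pm\geq0$ and $c_i>0$, where each $H_i\cap\Omega$ projects to a compact immersed hypersurface of $\Omega/\Gamma$.
\end{theorem}

\begin{proof}
By Theorem~\ref{ac}, $\omega-\omega^{ac}=\omega-c_+\omega_+$ is closed. It is thus an invariant positive form with singular $\eta$-marginal. Applying the same theorem to it with the orientation of lines reversed, we find $c_-$ such that $\omega-c_+\omega_+-c_-\omega_-$ is positive and has two singular marginals. By Theorem~\ref{Crofton} this form equals $\omega_\nu$, and $\nu$ is invariant by uniqueness.

The non-atomic part of $\nu$ satisfies the hypotheses of Theorem~\ref{drift}, so it vanishes. Since $\nu$ is a Radon measure, the orbit of each atom is a locally finite family of hyperplanes, and hence projects to a compact immersed hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-II}]
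Apply Theorem~\ref{forms} to $\omega_d$. By the last assertion of Lemma~\ref{form}, no term $\omega_{H_i}$ appears. So $d$ and $c_+F(x,y)+c_-F(y,x)$ have the same form, and the same lemma provides $f$.

Conversely, a partition of unity gives a continuous $\Gamma$-equivariant lift of $\Omega$ to the cone. With this lift the right side of~\eqref{Funk} is $\Gamma$-invariant, and so all pairs $(c_+,c_-)$ occur.
\end{proof}

To pass from convex domains to manifolds, we identify the universal cover. The first half of the argument is a version of Hamel's classical alternative between spherical and convex Desarguesian spaces (see~\cite{Busemann:1955}).

\begin{proposition}\label{developing}
Let $d$ be a possibly asymmetric locally projective metric on a closed manifold $M$ of dimension $n\geq2$ whose fundamental group is infinite and word hyperbolic. Then $M=\Omega/\Gamma$ for a strictly convex domain $\Omega$, and $d$ lifts to a weak projective metric on $\Omega$.
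\end{proposition}

\begin{proof}
The transition maps between the given charts locally preserve betweenness. By the local form of the fundamental theorem of projective geometry~\cite{Shiffman}, they are locally projective. So $M$ is a projective manifold, with a developing map from its universal cover $\widetilde M$ to the sphere $S^n$. Since $M$ is compact, the lifted length metric is proper. Any two points of $\widetilde M$ are joined by a shortest curve, and this curve is a projective segment.

Suppose that a segment from $x$ to $x'$ develops onto half a great circle. The directions at $x$ whose half circles lift to segments ending at $x'$ form an open set, on which the length is locally constant. Indeed, near one such segment we may smooth the local metric by averaging, as in Lemma~\ref{form}. The length is then a sum of distances between successive points of a fine subdivision, and its derivative vanishes by~\eqref{variation}. Constancy passes to the limit.

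Segments of a fixed length stay in a compact set, so each component of this set of directions is also closed. Thus every line from $x$ reaches $x'$, always with the same length. No shortest curve from $x$ can continue past $x'$, for otherwise there would be a shortest curve with a corner. Hence $\widetilde M$ is compact, contrary to our hypothesis.

All segments therefore develop to arcs shorter than a half circle. It follows that the developing map is injective, that its image $\Omega$ is convex, and that every segment is shortest. The space $\Omega$ is quasi-isometric to $\pi_1(M)$, and its segments are uniform quasi-geodesics.

Suppose that $\overline\Omega$ contains two antipodal points $\pm p$. Then every point of $\Omega$ lies on a line of $\Omega$ from $-p$ to $p$. The ray from $x'$ to $p$ is a limit of segments joining $x'$ to points of the ray from $x$ to $p$. By the stability of quasi-geodesics in hyperbolic spaces, the two rays stay a bounded distance apart, and the same holds for $-p$. So all these lines have the same two ends, and they lie in a uniform neighborhood of any one of them. Then $\Omega$ has two ends, although it is homeomorphic to $\R^n$.

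Thus $\Omega$ is properly convex, and it is strictly convex by Theorem~\ref{Benoist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-I}]
By Proposition~\ref{developing}, Theorem~\ref{thm-II} applies to the lift of $d$. Averaging the resulting formulas for $d(x,y)$ and $d(y,x)$ gives $d=(c_++c_-)\,d_\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-III}]
The distance of the Finsler metric is locally projective, so Proposition~\ref{developing} and Theorem~\ref{thm-II} apply. The symmetrization of the metric is then a positive multiple of the Hilbert metric. If $j$ is the gauge of $\Omega$ about one of its points, it follows that $j(v)+j(-v)$ is $C^2$ away from the origin. Both summands are convex, so $j$ has a locally bounded Hessian there, and $\partial\Omega$ is $C^{1,1}$.

The proof of Lemma~\ref{curvature} showed that $D^2\varphi$ is singular unless $\Omega$ is an ellipsoid. So we may take $\Omega$ to be the unit ball, where $d_\Omega$ is the hyperbolic metric. By the power of a point,
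$$
F(x,y)-F(y,x)=\log(1-|x|^2)-\log(1-|y|^2).
$$
Hence the Finsler metric and a multiple of the hyperbolic metric differ by an exact form on $\Omega$. This form is $\Gamma$-invariant, and so it descends to a closed form on $M$.
\end{proof}

\section{Questions and remarks}\label{sec-questions}

\subsection{Domains that are not strictly convex}

\begin{question}
Does Theorem~\ref{thm-II} hold for every divisible properly convex domain of dimension at least three whose cone is not a product?
\end{question}

Our proof does not cover this case. Sections need not shrink to points, and a hyperplane that meets $\Omega$ in a simplex leaves no room for the drift. Some irreducibility is necessary: on the simplex itself, each function $|\log(x_iy_j/x_jy_i)|$ is a weak projective metric invariant under all diagonal matrices.

\subsection{Quotients of finite volume}

\begin{question}
Does Theorem~\ref{thm-II} remain true if $\Omega$ is strictly convex and $\Omega/\Gamma$ is only assumed to have finite Hilbert volume?
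\end{question}

Theorem~\ref{Crofton} holds on any strictly convex $C^1$ domain of dimension at least three. The arguments of Sections~\ref{sec-ac} and~\ref{sec-drift}, however, take limits of normalized charts, and these could now escape into a cusp.

\end{document}
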